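\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\1}{\mathbf 1}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bj}{\mathbf j}
\newcommand{\ca}{c_{\rm abs}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Ent}{Ent}

\title{The Robust Sensitivity Conjecture on the Hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f:\{-1,1\}^n\to\{-1,1\}$, and let $s_f(x)$ be the number of neighbours of $x$ at which $f$ differs from $f(x)$. For every integer $k\geq1$ we show that
\[
\sum_{A\subset[n]}|A|^k\widehat f(A)^2\leq(2k-1)!!\;\E\,s_f^k .
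\]
This proves the moment conjecture of Gopalan, Servedio, Tal and Wigderson, their robust analogue of the sensitivity conjecture. The comparison extends to all real exponents $\alpha\geq1$. With a higher moment of $s_f$ on the right, we find the optimal order of the constant. As an application, a function of maximal sensitivity $s$ has Fourier weight at most $\varepsilon$ above degree $O(s\log(1/\varepsilon)/\log\log(1/\varepsilon))$, and this is sharp until it reaches Huang's bound $s^2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega_n=\{-1,1\}^n$ carry the uniform probability measure, and let $f:\Omega_n\to\{-1,1\}$ be a Boolean function. Two random variables measure the roughness of $f$. The first is the \emph{sensitivity}
\[
s_f(x)=\#\{j\in[n]:f(x^{(j)})\neq f(x)\},
\]
where $x^{(j)}$ is $x$ with its $j$-th sign reversed. The second is the \emph{Fourier degree} $d_f$, whose law is
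\[
\PP(d_f=m)=\sum_{|A|=m}\widehat f(A)^2 .
\]
We write $\|\cdot\|_\alpha$ for the $L_\alpha$ norm of a random variable. Thus $\|s_f\|_\infty$ is the maximal sensitivity of $f$ and $\|d_f\|_\infty$ is its degree. The Walsh Laplacian satisfies $\Delta f=s_ff$, and therefore
\begin{equation}\label{eq:first-two}
\E\,d_f=\E\,s_f,\qquad \E\,d_f^2=\E\,s_f^2 .
\end{equation}

The sensitivity conjecture of Nisan and Szegedy \cite{NS1994}, proved by Huang \cite{Huang2019}, compares the maxima of these two variables. In 2016, Gopalan, Servedio, Tal and Wigderson \cite{GSTW2016} proposed a robust analogue: low sensitivity at most inputs should force most of the Fourier weight onto small sets. Precisely, they conjectured that for each integer $k\geq1$ there is a constant $a_k$ such that
\begin{equation}\label{eq:conjecture}
\E\,d_f^k\leq a_k\,\E\,s_f^k
\end{equation}
for all $n$ and all Boolean $f$. The known bounds for the higher moments of $d_f$ use the maximal sensitivity.

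\begin{prop}[\cite{GSTW2016,Huang2019}]\label{prop:known}
Every Boolean function $f$ satisfies
\begin{equation}\label{eq:known-gstw}
\|d_f\|_k\leq\ca\,k\,\|s_f\|_\infty,\qquad k\geq1,
\end{equation}
and
\begin{equation}\label{eq:known-huang}
\|d_f\|_\infty\leq\|s_f\|_\infty^2 .
\end{equation}
\end{prop}

One input of sensitivity $n$ makes both bounds trivial, so they do not give \eqref{eq:conjecture}. Moments of $s_f$ of order at most one control Fourier tails through isoperimetric inequalities; see \cite{EKLM}. The approach to \eqref{eq:conjecture} suggested in \cite{GSTW2016} rests on a further conjecture about trees of sensitive edges. To our knowledge, \eqref{eq:conjecture} has remained open for every $k\geq3$. Our first theorem proves it.

\begin{thm}\label{thm:main}
Let $f$ be a Boolean function. For every integer $k\geq1$,
\begin{equation}\label{eq:main-integer}
\E\,d_f^k\leq(2k-1)!!\;\E\,s_f^k .
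\end{equation}
In particular, $\|d_f\|_k\leq k\|s_f\|_k$. Moreover, $\|d_f\|_\alpha\leq\ca\,\alpha\,\|s_f\|_\alpha$ for every real $\alpha\geq1$.
\end{thm}

One step of the proof resembles an idea of Jiao, Luo, Zanin and Zhou \cite{JLZZ2026}, who used it for the sharp fractional Riesz estimate on $\Omega_n$. They lift a function to $\Omega_n\times\Omega_n$ by $(\mathcal Jf)(x,y)=f(xy)$ and give each of the two variables its own system of exponential clocks. The operator of interest is then the average of an operator which can be estimated with the clocks frozen.

Our representation of a derivative of order $k$ can be written with the same lifting and two clock systems. Each of the $k$ coordinates is flipped twice, once by each system, so the product $xy$ runs through a closed walk of length $2k$. We keep the walk only if $f$ changes sign at every step. A signed average of these walks recovers the derivative exactly (Proposition \ref{prop:representation}), whereas a single clock system does not (Remark \ref{rem:one-clock}). Our frozen operator is nonlinear and differs from that of \cite{JLZZ2026}. Its signs come from Huang's matrices, and a count of walks takes the place of the product BMO estimate and the interpolation used there. A closed walk is connected and can be explored from any of its vertices. This is what allows us to replace the maximum of $s_f$ by a moment.

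The representation also shows that there are many such walks. An entropy argument turns their number into a better constant.

\begin{thm}\label{thm:sharp}
For every Boolean function $f$ and every integer $k\geq2$,
\[
\|d_f\|_k\leq\ca\,\frac{k}{\log k}\,\|s_f\|_{3k}.
\]
The order $k/\log k$ is optimal, even if $\|s_f\|_{3k}$ is replaced by $\|s_f\|_\infty$.
\end{thm}

Thus Theorem \ref{thm:sharp} improves \eqref{eq:known-gstw}, the main result of \cite{GSTW2016}, in both the constant and the norm.

\begin{rem}
The best constant in \eqref{eq:conjecture} satisfies $\ca^{-1}k/\log k\leq a_k^{1/k}\leq k$ for $k\geq2$. We have not closed this logarithmic gap: we do not know whether $3k$ can be replaced by $k$ in Theorem \ref{thm:sharp}. We make no claim about the tree conjecture of \cite{GSTW2016}.
\end{rem}

Section \ref{sec:preliminaries} fixes the notation, and Section \ref{sec:representation} contains the two-clock representation. Theorems \ref{thm:main} and \ref{thm:sharp} are proved in Sections \ref{sec:moments} and \ref{sec:sharp}, except for the optimality, which is shown in Section \ref{sec:lower}. Section \ref{sec:applications} gives applications to polynomial approximation and to Fourier growth.

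\section{Preliminaries}\label{sec:preliminaries}

The symbol $\ca$ stands for a positive absolute constant that may change at each occurrence. Logarithms are natural, and $(m)_k=m(m-1)\cdots(m-k+1)$. Throughout, $f$ is Boolean, and we write $s=s_f$ when $f$ is fixed.

\subsection{Derivatives and faces}

Let $w_A(x)=\prod_{j\in A}x_j$ and $\widehat g(A)=\E[gw_A]$. Put
\[
D_jg(x)=\frac{g(x)-g(x^{(j)})}2,\qquad D_S=\prod_{j\in S}D_j,\qquad\Delta=\sum_{j=1}^nD_j .
\]
Each $D_S$ is a contraction on $L_1$ and on $L_\infty$, and it projects onto the span of $\{w_A:A\supset S\}$.

A \emph{$k$-face} with direction set $S$, $|S|=k$, is a subset $Q\subset\Omega_n$ obtained by fixing the coordinates outside $S$. For $x\in Q$,
\begin{equation}\label{eq:derivative}
D_Sg(x)=2^{-k}w_S(x)\sum_{y\in Q}w_S(y)g(y).
\end{equation}
We call $Q$ \emph{full} if the integer $\sum_{y\in Q}w_S(y)f(y)$ is nonzero. Splitting this sum shows that a full face contains, for every $U\subset S$, a full face with direction set $U$. Set
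\[
\mathcal U_k(f)=\sum_{|S|=k}\|D_Sf\|_1 .
\]
Since $|D_Sf|\leq1$, Parseval's identity gives
\begin{equation}\label{eq:factorial}
\E\,(d_f)_k=k!\sum_{|S|=k}\|D_Sf\|_2^2\leq k!\,\mathcal U_k(f).
\end{equation}

The next lemma converts factorial moments into ordinary ones. Let $f_N$ be the function on $\Omega_{nN}$ obtained from $f$ by replacing each variable with a product of $N$ new variables.

\begin{lem}\label{lem:parity}
The variables $d_{f_N}$ and $s_{f_N}$ have the same laws as $Nd_f$ and $Ns_f$, and $\mathcal U_k(f_N)\geq N^k\mathcal U_k(f)$. Consequently, for $k\geq1$ and $0\leq\theta<1$,
\[
\E\,d_f^{k+\theta}=\lim_{N\to\infty}N^{-k-\theta}\,\E\big[(d_{f_N})_k\,d_{f_N}^\theta\big].
\]
\end{lem}

\begin{proof}
The substitution preserves the measure and turns $w_A$ into a Walsh function of degree $N|A|$. Flipping any variable of the $j$-th block flips the $j$-th argument of $f$. This gives the two laws. For the inequality, keep only the sets $S$ that meet each block at most once.
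\end{proof}

\subsection{Fractional powers}

Let $0<\theta<1$ and let $\rho_1,\dots,\rho_n$ be independent exponential variables of mean one. For $A\neq\emptyset$, the first clock in $A$ rings at rate $|A|$. As in \cite{JLZZ2026}, a power of this time produces a fractional power of $|A|$:
\[
\Gamma(1-\theta)|A|^\theta=\E\Big(\min_{j\in A}\rho_j\Big)^{-\theta}=\theta\int_0^\infty\PP\Big(\min_{j\in A}\rho_j\leq t\Big)\frac{dt}{t^{1+\theta}} .
\]
In operator form this is the classical formula
\begin{equation}\label{eq:fractional}
\Delta^\theta=c_\theta\int_0^\infty(1-e^{-t\Delta})\frac{dt}{t^{1+\theta}},\qquad c_\theta=\frac{\theta}{\Gamma(1-\theta)}\leq2\theta(1-\theta).
\end{equation}
We shall also use that, for $\lambda>0$,
\begin{equation}\label{eq:integrals}
\int_0^\infty\min\{1,t\lambda\}\frac{dt}{t^{1+\theta}}=\frac{\lambda^\theta}{\theta(1-\theta)},\qquad
\int_0^\infty(1-t\lambda)_+\frac{dt}{t^{\theta}}=\frac{\lambda^{\theta-1}}{(1-\theta)(2-\theta)} .
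\end{equation}

\subsection{Entropy}

Let $\Ent(X)$ be the Shannon entropy of a random variable with finitely many values. For a positive function $\varphi$ on the range of $X$, Jensen's inequality gives
\begin{equation}\label{eq:gibbs}
\log\sum_x\varphi(x)\geq\Ent(X)+\E\log\varphi(X).
\end{equation}

\begin{lem}[Shearer \cite{CGFS1986}]\label{lem:shearer}
If each index of the random vector $(X_i)_i$ belongs to at least $m$ of the sets $B_1,\dots,B_p$, then
\[
\sum_{a=1}^p\Ent\big((X_i)_{i\in B_a}\big)\geq m\,\Ent\big((X_i)_i\big).
\]
\end{lem}

\section{Reduction to closed walks via a two-clock representation}\label{sec:representation}

\subsection{The operator $\mathcal A_S$}

An edge $\{x,x^{(j)}\}$ is \emph{sensitive} if $f(x)\neq f(x^{(j)})$. We then also say that the direction $j$ is sensitive at $x$. A point $x$ and a word $\omega=(\omega_1,\dots,\omega_m)$ in the alphabet $[n]$ define the walk that starts at $x$ and flips the coordinates $\omega_1,\dots,\omega_m$ in turn. The walk is sensitive if all its edges are.

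Fix $S\subset[n]$ with $|S|=k\geq1$. Let $\mathcal W_S$ be the set of words of length $2k$ in which each element of $S$ occurs exactly twice. Then
\[
|\mathcal W_S|=\frac{(2k)!}{2^k}=k!\,(2k-1)!! .
\]
A word $\omega\in\mathcal W_S$ defines a pairing of the positions $1,\dots,2k$. Let $\epsilon(\omega)$ be $1$ or $-1$ according as the number of crossings of this pairing is even or odd. A \emph{loop} of a face $Q$ with direction set $S$ is a sensitive walk given by some $x\in Q$ and $\omega\in\mathcal W_S$. Put
\[
F_\omega(x)=f(x)\,\1\{\text{the walk $(x,\omega)$ is sensitive}\}.
\]

Let $\tau=(\tau_j)_{j\in S}$ and $\sigma=(\sigma_j)_{j\in S}$ be two independent systems of independent exponential clocks of mean one. Let $\xi^\tau(t)\in\Omega_n$ equal $-1$ exactly at those $j\in S$ with $\tau_j\leq t$, and define $\xi^\sigma(t)$ in the same way. Listing the indices of the $2k$ clocks in the order in which they ring gives a word $\omega(\tau,\sigma)$, which is uniformly distributed on $\mathcal W_S$. Define
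\[
(\mathcal A_Sf)(\tau,\sigma)=\epsilon(\omega)F_\omega,\qquad\omega=\omega(\tau,\sigma).
\]
This function is nonzero at $x$ precisely when
\[
t\longmapsto(\mathcal Jf)\big(x\xi^\tau(t),\xi^\sigma(t)\big)
\]
changes sign each time a clock rings.

\subsection{Probabilistic representation}

\begin{prop}\label{prop:representation}
If $|S|=k\geq1$, then
\[
D_Sf=(2k-1)!!\;D_S\,\E_{\tau,\sigma}\,\mathcal A_Sf .
\]
Equivalently,
\begin{equation}\label{eq:representation}
k!\,D_Sf=\sum_{\omega\in\mathcal W_S}\epsilon(\omega)D_SF_\omega .
\end{equation}
\end{prop}

The matrices in the proof are those of Huang \cite{Huang2019}, in the Clifford form of \cite{Karasev2019,Mathews2019}. The cancellation of traces is the standard one from index theory; compare \cite{ASS1994,MS1967}.

\begin{proof}
Fix a face $Q$ with direction set $S$. For $j\in S$, let $c_j$ be the $Q\times Q$ matrix whose only nonzero entries are
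\[
c_j(y,y^{(j)})=\prod_{i\in S,\ i<j}y_i .
\]
Then $c_j^2=1$ and $c_ic_j=-c_jc_i$ for $i\neq j$. Hence
\begin{equation}\label{eq:sign}
c_{\omega_1}\cdots c_{\omega_{2k}}=\epsilon(\omega)\cdot1,\qquad\omega\in\mathcal W_S .
\end{equation}
Let $\mathsf F$ and $\mathsf W$ be the diagonal matrices with entries $f(y)$ and $w_S(y)$. The matrix $b_j=\frac12(c_j-\mathsf Fc_j\mathsf F)$ agrees with $c_j$ on the sensitive edges and vanishes elsewhere. For $a\in\mathbb R^S$ put
\[
\mathsf B=\sum_{j\in S}a_jb_j,\qquad\mathsf C=\sum_{j\in S}a_j(c_j-b_j),\qquad\mathsf G=\mathsf W\mathsf F .
\]
We have $(\mathsf B+\mathsf C)^2=|a|^2$. Conjugation by $\mathsf F$ fixes $\mathsf C$ and changes the sign of $\mathsf B$, so also $(\mathsf C-\mathsf B)^2=|a|^2$. Adding these identities gives
\[
\mathsf B^2+\mathsf C^2=|a|^2 .
\]
The matrix $\mathsf C$ commutes with $\mathsf F$ and anticommutes with $\mathsf W$, so it anticommutes with $\mathsf G$. For $r\geq1$ it follows that
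\[
\Tr(\mathsf G\mathsf C^{2r})=\Tr(\mathsf C\mathsf G\mathsf C^{2r-1})=-\Tr(\mathsf G\mathsf C^{2r}),
\]
and this trace vanishes. Therefore
\[
\Tr(\mathsf G\mathsf B^{2k})=\Tr\big(\mathsf G(|a|^2-\mathsf C^2)^k\big)=|a|^{2k}\Tr\mathsf G .
\]
Comparing the coefficients of $\prod_{j\in S}a_j^2$, we obtain
\[
\sum_{\omega\in\mathcal W_S}\Tr(\mathsf G\,b_{\omega_1}\cdots b_{\omega_{2k}})=k!\,\Tr\mathsf G .
\]
By \eqref{eq:sign}, the $(y,y)$ entry of $b_{\omega_1}\cdots b_{\omega_{2k}}$ is $\epsilon(\omega)$ if the walk $(y,\omega)$ is sensitive, and is zero otherwise. Thus
\begin{equation}\label{eq:face-identity}
\sum_{\omega\in\mathcal W_S}\epsilon(\omega)\sum_{y\in Q}w_S(y)F_\omega(y)=k!\sum_{y\in Q}w_S(y)f(y).
\end{equation}
By \eqref{eq:derivative}, this is \eqref{eq:representation} on $Q$.
\end{proof}

\begin{lem}\label{lem:many-loops}
A full $k$-face, $k\geq1$, has at least $k!$ loops.
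\end{lem}

\begin{proof}
Each loop contributes $\pm1$ to the left side of \eqref{eq:face-identity}. The right side is a nonzero multiple of $k!$.
\end{proof}

\begin{rem}\label{rem:one-clock}
One clock system would produce walks that use each direction once, and these cannot represent $D_Sf$. Let $f$ equal $-1$ at exactly one point of $\Omega_3$. Then $D_{\{1,2,3\}}f\neq0$. The sensitive edges form a star, so no sensitive walk of length three uses three different directions.
\end{rem}

\section{The moment inequality}\label{sec:moments}

\subsection{Counting sensitive diagrams}

A \emph{diagram} $H$ is a finite connected multigraph with vertex set $V$ and a root $o\in V$, whose edges are coloured with $r\geq1$ colours, all of which are used. A \emph{labelling} $\bj$ assigns distinct directions in $[n]$ to the colours. A \emph{realization} with labelling $\bj$ is a map $y:V\to\Omega_n$ that sends each edge of colour $c$ to a sensitive edge of direction $\bj(c)$. The map $y$ need not be injective. It determines $\bj$, and it is determined by $\bj$ and its value at any one vertex.

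For a tree with distinct colours, the second part of the next lemma is an inequality of Sidorenko \cite{Sidorenko1994}, which was used in \cite{GSTW2016}.

\begin{lem}\label{lem:diagram}
Let $H$ be a diagram with $r$ colours.
\begin{enumerate}
\item[(i)] Let $v\in V$, $x\in\Omega_n$ and $M>0$. At most $M^r$ realizations satisfy $y(v)=x$ and $s(y(u))\leq M$ for all $u\in V$.
\item[(ii)] The total number of realizations is at most $2^n\,\E\,s^r$.
\end{enumerate}
\end{lem}

\begin{proof}
For each $v\in V$, fix an order of the edges that explores $H$ from $v$: every edge has an endpoint which is $v$ or lies on an earlier edge. Let $p(v,c)$ be such an endpoint for the first edge of colour $c$.

Start from $y(v)=x$ and go through the edges in this order. When a colour $c$ first appears, the point $y(p(v,c))$ is already known; choose $\bj(c)$ uniformly among the directions sensitive there. Abandon the attempt if a requirement fails. Each realization with $y(v)=x$ is produced with probability $\prod_cs(y(p(v,c)))^{-1}$. Hence
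\begin{equation}\label{eq:exploration}
\sum_{y:\,y(v)=x}\ \prod_c\frac1{s(y(p(v,c)))}\leq1 .
\end{equation}
This gives (i).

For (ii), let $\nu$ be a stationary probability vector of the stochastic matrix
\[
P(v,u)=\frac1r\,\#\{c:p(v,c)=u\},\qquad u,v\in V.
\]
For a realization $y$, put
\[
Z_v(y)=\frac{s(y(v))^r}{\prod_cs(y(p(v,c)))} .
\]
Stationarity gives $\sum_v\nu(v)\log Z_v(y)=0$. By the arithmetic--geometric mean inequality, $1\leq\sum_v\nu(v)Z_v(y)$. Now sum over $y$. By \eqref{eq:exploration}, $\sum_yZ_v(y)\leq\sum_xs(x)^r$ for every $v$, and (ii) follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} for integer exponents}

A pairing $\pi$ of $\{1,\dots,2k\}$ defines a diagram $H_\pi$ with $k$ colours. It is the rooted cycle of length $2k$ in which paired edges have the same colour. Its labellings are the words with pairing $\pi$, and its realizations are the corresponding loops. There are $(2k-1)!!$ pairings. By \eqref{eq:representation} and Lemma \ref{lem:diagram}(ii),
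\begin{equation}\label{eq:U-bound}
k!\,\mathcal U_k(f)\leq\sum_{|S|=k}\ \sum_{\omega\in\mathcal W_S}\|F_\omega\|_1\leq(2k-1)!!\;\E\,s_f^k .
\end{equation}
Apply \eqref{eq:factorial} and \eqref{eq:U-bound} to $f_N$, divide by $N^k$ and let $N\to\infty$. Lemma \ref{lem:parity} yields \eqref{eq:main-integer}. Finally, $(2k-1)!!\leq k^k$, because the numbers $1,3,\dots,2k-1$ have mean $k$. \qed

\subsection{A fractional estimate for diagrams}

Let $\bj$ be a labelling of a diagram $H$. Put $F_{\bj}(x)=f(x)$ if some realization with labelling $\bj$ has $y(o)=x$, and put $F_{\bj}(x)=0$ otherwise. For $H_\pi$ these are the functions $F_\omega$.

\begin{lem}\label{lem:fractional}
If $H$ has $r\geq2$ colours and $0<\theta<1$, then
\[
\sum_{\bj}\|\Delta^\theta F_{\bj}\|_1\leq14\,|V|^2\,\E\,s^{r+\theta}.
\]
\end{lem}

\begin{proof}
For a realization $y$ put $\lambda(y)=\sum_{v\in V}s(y(v))$. Apply Lemma \ref{lem:diagram}(i) at a vertex where $s(y(v))$ is largest. This gives
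\begin{equation}\label{eq:lambda}
\sum_y\lambda(y)^\theta\leq|V|^2\sum_xs(x)^{r+\theta}.
\end{equation}
For $t>0$, let $G_{\bj,t}$ be obtained from $F_{\bj}$ by multiplying the value at each root $y(o)$ by $(1-t\lambda(y))_+$. Since $e^{-t\Delta}$ is a contraction on $L_1$,
\begin{equation}\label{eq:splitting}
\|(1-e^{-t\Delta})F_{\bj}\|_1\leq2\|F_{\bj}-G_{\bj,t}\|_1+t\sum_{l=1}^n\|D_lG_{\bj,t}\|_1 .
\end{equation}
Here $2^n\|D_lG\|_1$ is the sum of $|G(x)-G(x^{(l)})|$ over the edges of direction $l$.

Call $l$ \emph{free} for $y$ if it is not sensitive at any point $y(v)$. In that case, flipping $l$ at all these points gives a realization $y^{(l)}$ with the same labelling and the same values of $f$, and $l$ is free for $y^{(l)}$. At most $\lambda(y)$ directions are not free for $y$. For those we use $|G(x)-G(x^{(l)})|\leq|G(x)|+|G(x^{(l)})|$. We obtain
\begin{multline*}
2^n\sum_{\bj}\sum_l\|D_lG_{\bj,t}\|_1\\
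\leq\sum_y\lambda(1-t\lambda)_++\sum_{(y,l)}\big((1-t\lambda')_+-(1-t\lambda)_+\big).
\end{multline*}
Here $\lambda=\lambda(y)$ and $\lambda'=\lambda(y^{(l)})$, and the last sum runs over the pairs with $l$ free for $y$ and $\lambda'<\lambda$. Combining this with \eqref{eq:fractional}, \eqref{eq:integrals} and \eqref{eq:splitting}, we get
\begin{equation}\label{eq:Sigma}
2^n\sum_{\bj}\|\Delta^\theta F_{\bj}\|_1\leq6\sum_y\lambda^\theta+2\theta\,\Sigma,\qquad\Sigma=\sum_{(y,l)}\big((\lambda')^{\theta-1}-\lambda^{\theta-1}\big).
\end{equation}

Each term of $\Sigma$ is at most $(\lambda')^{\theta-1}(\lambda-\lambda')/\lambda$. The difference $\lambda-\lambda'$ is at most the number of pairs $(v,i)$ such that $i$ is sensitive at $y(v)$ but not at $y(v)^{(l)}$. For such a pair put $z=y(v)^{(i)}$. Since $l$ is free, both $i$ and $l$ are sensitive at $z$. Hence
\[
\Sigma\leq\sum_{(y,l,v,i)}\frac{(\lambda')^{\theta-1}}{\lambda}=\Sigma_1+\Sigma_2,
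\]
where $\Sigma_1$ collects the terms with $s(z)\leq\lambda'$ and $\Sigma_2$ collects the others.

In $\Sigma_1$, fix $(y,v,i)$. There are at most $s(z)$ choices of $l$, and together they contribute at most $s(z)^\theta/\lambda\leq\lambda^{\theta-1}$. Each $y$ has at most $\lambda$ pairs $(v,i)$. Thus
\[
\Sigma_1\leq\sum_y\lambda^\theta .
\]

In $\Sigma_2$, fix $v$ and $z$. There are at most $s(z)^2$ choices of $(i,l)$, and each determines the value of $y^{(l)}$ at $v$. By Lemma \ref{lem:diagram}(i), at most $u^r$ realizations with this value have $\lambda'\leq u$. Each term is at most $(\lambda')^{\theta-2}$, and $\lambda'<s(z)$. Partial summation bounds the sum over $y^{(l)}$ by
\[
s(z)^{r+\theta-2}+(2-\theta)\int_0^{s(z)}u^{r+\theta-3}\,du=\frac r{r+\theta-2}\,s(z)^{r+\theta-2}.
\]
Since $r\theta/(r+\theta-2)\leq3$ for $r\geq2$, it follows that
\[
\theta\,\Sigma_2\leq3|V|\sum_zs(z)^{r+\theta}.
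\]
Inserting these two bounds and \eqref{eq:lambda} into \eqref{eq:Sigma} proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} for real exponents}

Let $\alpha=k+\theta$ with $k$ an integer and $0<\theta<1$. Suppose first that $k\geq2$. By \eqref{eq:representation} and Lemma \ref{lem:fractional}, applied to each $H_\pi$,
\begin{align*}
\E\big[(d_f)_k\,d_f^\theta\big]&=k!\sum_{|S|=k}\E\big[f\,\Delta^\theta D_Sf\big]\\
&\leq\sum_{|S|=k}\ \sum_{\omega\in\mathcal W_S}\|\Delta^\theta F_\omega\|_1\leq56k^2(2k-1)!!\;\E\,s_f^\alpha .
\end{align*}
By Lemma \ref{lem:parity}, the same bound holds for $\E\,d_f^\alpha$. Taking $\alpha$-th roots gives the assertion.

Now let $k=1$. For $t>0$, let $h_j$ agree with $D_jf$ at the points where $\max\{s(x),s(x^{(j)})\}>1/t$, and let it vanish elsewhere. Then $D_jh_j=h_j$ and
\[
\Delta f=\sum_jh_j+g,\qquad|g|\leq s\1_{\{ts\leq1\}},\qquad\sum_j\|h_j\|_2^2\leq2\,\E\big[s\1_{\{ts>1\}}\big].
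\]
Thus $|A|\widehat f(A)=\sum_{j\in A}\widehat{h_j}(A)+\widehat g(A)$. The Cauchy--Schwarz inequality and the bound $1-e^{-t|A|}\leq\min\{1,t|A|\}$ give
\[
\sum_A|A|(1-e^{-t|A|})\widehat f(A)^2\leq2\sum_j\|h_j\|_2^2+2t\|g\|_2^2\leq4\,\E\big[s\min\{1,ts\}\big].
\]
By \eqref{eq:fractional} and \eqref{eq:integrals}, $\E\,d_f^{1+\theta}\leq8\,\E\,s^{1+\theta}$. \qed

\section{The estimate with the sharp constant}\label{sec:sharp}

The upper bound in Theorem \ref{thm:sharp} is a consequence of the following estimate.

\begin{thm}\label{thm:derivatives}
For every Boolean function $f$ and every integer $k\geq2$,
\[
\mathcal U_k(f)\leq\Big(\frac{\ca\,\|s_f\|_{3k}}{\log k}\Big)^k .
\]
\end{thm}

We count the full faces by their loops. If the two occurrences of most letters are close together, a loop has a short description. If they are far apart, we delete a short arc of the loop, and most letters of that arc still occur in the remaining walk. We first show how to recover a face from such partial information.

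\subsection{Completing a diagram to a face}

By Lemma \ref{lem:many-loops}, every full $p$-face with $p\geq1$ has a vertex at which at least $2^{-p}p!$ of its loops start. We choose one such vertex and call it the \emph{anchor} of the face. A $0$-face is its own anchor.

\begin{lem}\label{lem:anchor}
Let $b\in\Omega_n$, $p\geq0$ and $M>0$. At most $(4M)^p$ full $p$-faces have anchor $b$ and satisfy $s\leq M$ at all their vertices.
\end{lem}

\begin{proof}
The case $p=0$ is clear. For $p\geq1$, Lemma \ref{lem:diagram}(i) shows that these faces have at most $(2p-1)!!\,M^p\leq2^pp!\,M^p$ loops starting at $b$ altogether. Each of them has at least $2^{-p}p!$ such loops, and a loop determines its face.
\end{proof}

A labelling $\bj$ of a diagram \emph{occurs at} a face $Q$ if some realization with labelling $\bj$ has $y(o)\in Q$. The next proof adapts the argument of \cite{GSTW2016} that a maximal sensitive tree can be translated in the directions it does not use.

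\begin{lem}\label{lem:completion}
Let $H$ be a diagram with $r$ colours, let $I$ be a set of at most $k$ colours, and let $M>0$. Consider the pairs $(Q,\bj)$ such that $Q$ is a full $k$-face on which $s\leq M$, the labelling $\bj$ occurs at $Q$, and $\bj(c)$ is a direction of $Q$ exactly when $c\in I$. The number of these pairs is at most
\[
2^{n+|V|}\,8^k\sum_{q=0}^{k-|I|}M^{k-|I|-q}\;\E\,s^{r+q}.
\]
\end{lem}

\begin{proof}
An \emph{extension of size $q$} is obtained from $H$ by attaching an ordered rooted tree to each vertex, with $q$ new edges in all, and giving each new edge its own new colour. Depth-first traversal of these trees encodes an extension by $|V|+2q$ bits. So there are at most $2^{|V|+2q}$ extensions of size $q$.

Fix a pair $(Q,\bj)$, and let $S$ be the direction set of $Q$. Consider the realizations $y$ of extensions of $H$ such that $y(o)\in Q$, the labelling extends $\bj$, and the new colours have directions in $S$. Choose one for which $q$ is largest. Let $U$ be the set of directions in $S$ that it does not use, so that $|U|=k-|I|-q$.

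No $u\in U$ is sensitive at a point of $y$, since otherwise we could attach one more edge. Flipping $u$ at all points of $y$ therefore preserves the values of $f$. It gives another realization of the same extension, with the same labelling and with root in $Q$. This realization is again maximal, so the step can be repeated. Hence the coordinates of $y(o)$ in $U$ can be prescribed arbitrarily. Choose a full face $Q'\subset Q$ with direction set $U$, let $b$ be its anchor, and make $y(o)$ agree with $b$ on $U$.

The pair $(Q,\bj)$ is determined by the extension, the realization $y$, the point $b$ and the face $Q'$. For a given extension, Lemma \ref{lem:diagram}(ii) leaves at most $2^n\,\E\,s^{r+q}$ choices of $y$. The set $S\setminus U$ can be read from $y$, and $b$ differs from $y(o)$ only on this set. This leaves at most $2^{|I|+q}$ choices of $b$. By Lemma \ref{lem:anchor}, there are at most $(4M)^{k-|I|-q}$ choices of $Q'$. It remains to note that $4^q\,2^{|I|+q}\,4^{k-|I|-q}\leq8^k$.
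\end{proof}

\subsection{Weighted walks in a full face}

Put
\[
\Lambda=\log k,\qquad\ell=\Big\lceil\frac k{\log\Lambda}\Big\rceil,\qquad m=2k-\ell .
\]
There is an absolute constant $k_0$ such that, for $k\geq k_0$,
\begin{equation}\label{eq:large-k}
1\leq\ell\leq k,\qquad\Lambda^{\ell/2}\leq e^k,\qquad\Lambda e^{-\Lambda\ell/(4k)}\leq1,\qquad\log\frac k\Lambda\geq\frac\Lambda2\geq1 .
\end{equation}
We assume $k\geq k_0$ in this subsection. Set $\mu(0)=1$ and
\[
\mu(g)=\frac\Lambda k\exp\Big(-\frac{\Lambda\bar g}{4k}\Big),\qquad\bar g=\min\{g,\,2k-g,\,\ell\},\qquad1\leq g<2k .
\]
By \eqref{eq:large-k},
\begin{equation}\label{eq:mass}
\sum_{g=0}^{2k-1}\mu(g)\leq1+\frac{2\Lambda}k\sum_{g\geq1}e^{-\Lambda g/(4k)}+2\Lambda e^{-\Lambda\ell/(4k)}\leq11 .
\end{equation}

Consider a word $\eta$ of length $m$ in which no letter occurs more than twice. Its \emph{pattern} is the sequence $\gamma=(\gamma_1,\dots,\gamma_m)$ in which $\gamma_t=0$ if the letter $\eta_t$ is new, and $\gamma_t=t-t'$ if it already occurred at position $t'<t$. We set
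\[
\wt(\eta)=\wt(\gamma)=\prod_{t=1}^m\mu(\gamma_t).
\]
Let $\mathcal P(Q)$ be the set of such words that describe some sensitive walk inside $Q$.

\begin{lem}\label{lem:entropy}
Every full $k$-face $Q$ satisfies
\[
\sum_{\eta\in\mathcal P(Q)}\wt(\eta)\geq\Big(\frac\Lambda{2e^2}\Big)^k .
\]
\end{lem}

\begin{proof}
Let $\mathcal L$ be the set of words of the loops of $Q$. By Lemma \ref{lem:many-loops},
\[
|\mathcal L|\geq2^{-k}k!\geq\Big(\frac k{2e}\Big)^k .
\]
A loop can be started at any of its vertices, so $\mathcal L$ is invariant under cyclic rotations. Let $\omega$ be uniform on $\mathcal L$ and put $\eta=(\omega_1,\dots,\omega_m)\in\mathcal P(Q)$. Lemma \ref{lem:shearer}, applied to the $2k$ cyclic intervals of length $m$, gives
\begin{equation}\label{eq:entropy}
\Ent(\eta)\geq\frac m{2k}\log|\mathcal L|\geq\frac m2\log\frac k{2e} .
\end{equation}

To estimate $\E\log\wt(\eta)$, fix a word of $\mathcal L$ and average over its $2k$ rotations. Take a letter whose two occurrences are at cyclic distance $g\leq k$. Since $\ell\leq k$, exactly $\ell+\bar g$ cyclic intervals of length $\ell$ contain at least one of them. So both occurrences lie in $\eta$ for exactly $m-\bar g$ rotations. For these rotations the letter contributes the factor $\mu(g)=\mu(2k-g)$ to $\wt(\eta)$, and for the others it contributes $1$. Its average contribution to $\log\wt(\eta)$ is
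\[
\frac{m-\bar g}{2k}\log\mu(g)\geq-\frac m{2k}\log\frac k\Lambda+\frac{\bar g}{2k}\log\frac k\Lambda-\frac{\Lambda\bar g}{4k}\geq-\frac m{2k}\log\frac k\Lambda,
\]
by \eqref{eq:large-k}. Summing over the $k$ letters, we get $\E\log\wt(\eta)\geq-\frac m2\log(k/\Lambda)$. Together with \eqref{eq:gibbs}, \eqref{eq:entropy} and \eqref{eq:large-k}, this yields
\[
\sum_{\eta\in\mathcal P(Q)}\wt(\eta)\geq\Big(\frac\Lambda{2e}\Big)^{k-\ell/2}\geq\Big(\frac\Lambda{2e^2}\Big)^k.\qedhere
\]
\end{proof}

\subsection{Proofs of Theorems \ref{thm:derivatives} and \ref{thm:sharp}}

\begin{proof}[Proof of Theorem \ref{thm:derivatives}]
For $k<k_0$ the assertion follows from \eqref{eq:U-bound}. Let $k\geq k_0$, let $f$ be nonconstant, and put $R=\|s_f\|_{3k}$. By Lemma \ref{lem:parity} we may replace $f$ with $f_N$, and so assume that $R\geq6k$. Since $|D_Sf|\leq1$, and $D_Sf$ vanishes outside the full faces with direction set $S$, it suffices to prove that
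\begin{equation}\label{eq:face-count}
\#\{\text{full $k$-faces}\}\leq2^n\Big(\frac{\ca R}\Lambda\Big)^k .
\end{equation}

First consider the full faces on which $s\leq\Lambda R$. Let $\mathcal Q$ be the set of these faces. A pattern $\gamma$ colours the path with $m$ edges. This gives a diagram, rooted at the start of the path, whose labellings are the words with pattern $\gamma$. If such a word lies in some $\mathcal P(Q)$, the number $r$ of colours satisfies $k-\ell/2\leq r\leq k$. Apply Lemma \ref{lem:completion} with $M=\Lambda R$ and with $I$ the set of all colours. The number of pairs $(Q,\eta)$ with $Q\in\mathcal Q$ and $\eta\in\mathcal P(Q)$ of pattern $\gamma$ is at most
\[
2^{n+2k+1}8^k\sum_{q=0}^{k-r}(\Lambda R)^{k-r-q}R^{r+q}\leq2^n\ca^k\Lambda^{\ell/2}R^k\leq2^n(\ca R)^k .
\]
Multiply by $\wt(\gamma)$ and sum over $\gamma$. By \eqref{eq:mass}, the weights sum to at most $11^{2k}$. Lemma \ref{lem:entropy} now gives
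\[
|\mathcal Q|\Big(\frac\Lambda{2e^2}\Big)^k\leq2^n(\ca R)^k,
\]
which is the required bound for $|\mathcal Q|$.

Next let $T=2^a\Lambda R$ with $a\in\{0,1,2,\dots\}$, and let $\mathcal Q_T$ be the set of full $k$-faces with $T<\max_Qs\leq2T$. Take for $H$ the star with $2k$ edges of distinct colours, rooted at its centre. Each $Q\in\mathcal Q_T$ has a vertex with more than $T-k$ sensitive directions that are not directions of $Q$. So at least $(T-3k)^{2k}\geq(T/2)^{2k}$ labellings by such directions occur at $Q$. Lemma \ref{lem:completion}, with $I=\emptyset$ and $M=2T$, gives
\[
|\mathcal Q_T|\Big(\frac T2\Big)^{2k}\leq2^{n+2k+1}8^k\sum_{q=0}^k(2T)^{k-q}R^{2k+q}\leq2^n\ca^k\,T^kR^{2k}.
\]
Hence $|\mathcal Q_T|\leq2^{n-ak}(\ca R/\Lambda)^k$. Summing over $a$ completes the proof of \eqref{eq:face-count}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
By \eqref{eq:factorial} and Theorem \ref{thm:derivatives},
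\[
\E\,(d_f)_k\leq\Big(\frac{\ca\,k\,\|s_f\|_{3k}}{\log k}\Big)^k .
\]
Apply this to $f_N$ and use Lemma \ref{lem:parity}. The optimality is Proposition \ref{prop:lower} below.
\end{proof}

\section{Lower estimates for the constants}\label{sec:lower}

\begin{prop}\label{prop:lower}
For every $k\geq2$ there is a nonconstant Boolean function $f$ with
\[
\|d_f\|_k\geq\frac1{8e}\,\frac k{\log k}\,\|s_f\|_\infty .
\]
\end{prop}

The example is a disjunction of Hamming codes. It is not new, and to our knowledge it goes back to \cite{GSTW2016}. We include the short computation.

\begin{lem}\label{lem:hamming}
Let $m=2^t-1$ with $t\geq1$. There is a Boolean function $f$ with $\|s_f\|_\infty=m$ such that
\[
\PP\Big(d_f=j\,\frac{m+1}2\Big)\geq\frac12\,j^{-j},\qquad1\leq j\leq m .
\]
\end{lem}

\begin{proof}
Let $h:\Omega_m\to\{0,1\}$ be the indicator of the Hamming code. No two codewords are adjacent, and every other point has exactly one neighbour in the code. Also, $h=(m+1)^{-1}\sum_Aw_A$, where $A$ runs over the dual code. This consists of $\emptyset$ and $m$ sets of size $(m+1)/2$. Put
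\[
f(x^1,\dots,x^m)=2\prod_{a=1}^m\big(1-h(x^a)\big)-1,\qquad x^a\in\Omega_m .
\]
The sensitivity is $m$ if at most one block is a codeword, and it is $0$ otherwise.

The function $1-h$ has Fourier weight $m^2/(m+1)^2$ at level $0$ and $m/(m+1)^2$ at level $(m+1)/2$. So the probability in question equals
\[
4\Big(\frac m{m+1}\Big)^{2m}\binom mjm^{-j}\geq4e^{-2}j^{-j}\geq\frac12\,j^{-j}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Let $j=\lfloor k/\log k\rfloor$ and take $m\geq j$ in Lemma \ref{lem:hamming}. Then $1\leq j\leq k$, so $j^j\leq e^k$. Hence
\[
\|d_f\|_k\geq\frac{jm}2\Big(\frac12e^{-k}\Big)^{1/k}\geq\frac{jm}{4e}\geq\frac1{8e}\,\frac{km}{\log k}.\qedhere
\]
\end{proof}

\section{Applications of the moment estimates}\label{sec:applications}

We begin with approximation by polynomials. Let $\deg_\varepsilon(f)$ be the least degree of a real polynomial $g$ with $\|f-g\|_2^2\leq\varepsilon$. Equivalently, it is the least integer $d\geq0$ with $\PP(d_f>d)\leq\varepsilon$. The bound of \cite{GSTW2016} is
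\[
\deg_\varepsilon(f)\leq\ca\|s_f\|_\infty\log(1/\varepsilon).
\]
We can now determine the worst case up to an absolute factor.

\begin{thm}\label{thm:approximation}
Let $s\geq1$ be an integer and let $L=\log(1/\varepsilon)\geq3$. Then
\[
\max_{\|s_f\|_\infty\leq s}\deg_\varepsilon(f)\asymp s\,\min\Big\{s,\ \frac L{\log L}\Big\}
\]
with absolute constants, the maximum being over Boolean functions of any number of variables. Moreover, the bound $\deg_\varepsilon(f)\leq\ca\,sL/\log L$ holds for every Boolean function on $\Omega_n$ with $\PP(s_f>s)\leq n^{-3\lceil L\rceil}$.
\end{thm}

\begin{proof}
Put $k=\lceil L\rceil$. The last hypothesis gives $\|s_f\|_{3k}\leq s+1$, because $s_f\leq n$. By Markov's inequality, $\PP(d_f>e\|d_f\|_k)\leq e^{-k}\leq\varepsilon$. Theorem \ref{thm:sharp} therefore gives $\deg_\varepsilon(f)\leq\ca\,sL/\log L$. When $\|s_f\|_\infty\leq s$, we also have $\deg_\varepsilon(f)\leq s^2$ by \eqref{eq:known-huang}.

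For the lower bound, choose $m=2^t-1$ with $s/2\leq m\leq s$, and put
\[
j=\min\Big\{m,\ \Big\lfloor\frac L{2\log L}\Big\rfloor\Big\}\geq1 .
\]
Then $\frac12j^{-j}\geq\frac12e^{-L/2}>\varepsilon$. The function of Lemma \ref{lem:hamming} thus has $\deg_\varepsilon(f)\geq jm/2$.
\end{proof}

We conclude with the $\ell_1$ norm of the Fourier coefficients on a fixed level. By \eqref{eq:known-gstw} and the relation between Fourier tails and these norms found by Tal \cite{Tal2017}, the norm on level $k$ is at most $(\ca\|s_f\|_\infty)^k$. Our estimates replace the maximum by a moment and gain a factor $(\log k)^k$.

\begin{prop}\label{prop:growth}
For every Boolean function $f$ and every integer $k\geq2$,
\[
\sum_{|S|=k}|\widehat f(S)|\leq\min\Big\{2\|s_f\|_k,\ \frac{\ca\,\|s_f\|_{3k}}{\log k}\Big\}^k .
\]
\end{prop}

\begin{proof}
We have $|\widehat f(S)|=|\E[w_SD_Sf]|\leq\|D_Sf\|_1$, so the left side is at most $\mathcal U_k(f)$. The first bound follows from \eqref{eq:U-bound}, since $(2k-1)!!\leq2^kk!$. The second is Theorem \ref{thm:derivatives}.
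\end{proof}

\end{document}
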